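\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\BL}{\mathbb{L}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\RI}{\mathrm{I}}
\newcommand{\tp}{{}^{\mathrm{t}}}
\newcommand{\ud}{\,\mathrm{d}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cnj}[thm]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title[Poisson Summation over Function Fields]{The Braverman--Kazhdan Poisson Summation Conjecture over Function Fields}
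\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a global function field. We prove the Poisson summation conjecture of Braverman and Kazhdan, as stated in the introduction of \cite{BK00}, for every product $G$ of general linear groups and every representation $\rho$ of the dual group that occurs in their proposal. The formula holds on the whole adelic $\rho$-Schwartz space, with arbitrary ramification, and its boundary terms vanish when a single local component has compact support on the group. For $\rho$ the standard representation of $\GL_n$, the conjecture follows from Poisson summation for matrices. We also construct automorphic theta functions with the expected functional equation. For an arbitrary split reductive group, we obtain a formula invariant under $G(k)\times G(k)$ whose boundary terms vanish when two local components have compact support. The approach is to separate the poles of global zeta integrals by cohomological degree rather than by position.
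\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec-I}

J. Tate (\cite{Tt50}) obtained the functional equation of Hecke $L$-functions over a global field $k$ from the Poisson summation formula for the adele ring $\BA$. R. Godement and H. Jacquet (\cite{GJ72}) treated the standard $L$-functions of $\GL_n$ in the same way, with the formula
\begin{equation}\label{GJ}
\sum_{\gamma\in\mathrm{Mat}_n(k)}\phi(\gamma)=\sum_{\gamma\in\mathrm{Mat}_n(k)}\widehat{\phi}(\gamma).
\end{equation}
It holds for every Schwartz function $\phi$. Each side is a sum over $\GL_n(k)$ plus a boundary term from the singular matrices. The boundary term on the left is zero if one local component of $\phi$ has compact support in $\GL_n$.

R. Langlands (\cite{L70}) attached $L$-functions $L(s,\pi,\rho)$ to any reductive group $G$ and any representation $\rho$ of its dual group. A. Braverman and D. Kazhdan (\cite{BK00}) predicted a Fourier theory for each pair $(G,\rho)$. Locally, it should consist of a Schwartz space $\CS_\rho$, a basic function and a Fourier operator $\CF_{\rho,\psi}$. Globally, they ask for the following replacement of \eqref{GJ}.

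\begin{cnj}[{\cite[Introduction]{BK00}}]\label{cnj:BK}
There is a linear functional $\epsilon_\rho$ on the adelic Schwartz space $\CS_\rho(G(\BA))$ with two properties.
\begin{enumerate}
\item[(P1)] If $\phi=\otimes_v\phi_v$ and some $\phi_v$ has compact support in $G(k_v)$, then $\epsilon_\rho(\phi)=\sum_{\gamma\in G(k)}\phi(\gamma)$.
\item[(P2)] For every $\phi$, one has $\epsilon_\rho(\CF_{\rho,\psi}(\phi))=\epsilon_\rho(\phi)$.
\end{enumerate}
\end{cnj}

Much of the non-Archimedean local theory is now in place. D. Jiang, Z. Luo and L. Zhang (\cite{JLZ}) established it for $\BG_m\times\Sp_{2n}$ and the standard representation, and left the global theory aside. Luo and B. C. Ng\^o (\cite{LN24}) computed the Fourier kernels for $\GL_2$, in the framework of \cite{N20}. J. Getz and his collaborators (\cite{GGH}) constructed Fourier operators spectrally. C.-H. Hsu and H. Yao (\cite{HY26}) constructed Schwartz spaces that produce the local $L$-factors, unconditionally for general linear groups.

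Less is known globally. Summation formulas on the varieties behind the doubling method are given in \cite{BK02} and \cite{GL21}. For general $\rho$, the closest earlier work is that of L. Lafforgue. He formulated nonlinear Poisson formulas with regularized boundary terms (\cite{Lf14}), and deduced them over function fields from automorphic transfer (\cite{Lf16}). The passage from functional equations to summation formulas through the spectral decomposition is his, and we use it here. As far as we know, Conjecture \ref{cnj:BK}, which asks for (P1) at every place and (P2) on the whole space, has not been proved for general $\rho$.

\subsection{Poisson summation on $G$}\label{ssec-results}

From now on $k$ is the function field of a smooth, projective, geometrically connected curve over $\mathbb{F}_q$, and $\psi$ is a non-trivial character of $\BA/k$. Let $G$ be a split connected reductive group with a character $\nu\colon G\to\BG_m$. As in \cite{BK00}, we take any algebraic representation $\rho$ of $G^\vee(\BC)$ such that
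\begin{equation}\label{rho}
\rho(\nu^\vee(z))=z\cdot\mathrm{Id},\qquad z\in\BC^\times.
\end{equation}
Every representation satisfies this condition once $G$ is replaced by $\BG_m\times G$.

In Section \ref{sec-local} we define a {\bf Schwartz space} $\CS_\rho(G(k_v))$ and a {\bf Fourier operator} $\CF_{\rho,\psi}$ on it, with no unproved hypothesis. The space contains $C_c^\infty(G(k_v))$ and the basic function, and it is stable under translations and under $\CF_{\rho,\psi}$. If $G$ is a product of general linear groups, it contains the Schwartz space of Hsu and Yao (Proposition \ref{pro:GL}). Our theorems therefore apply to their space by restriction.

\begin{thm}[Poisson Summation]\label{thm:BK}
Let $G$ be a product of general linear groups. Then Conjecture \ref{cnj:BK} holds over $k$ for every $\rho$ satisfying \eqref{rho}.
\end{thm}

The theorem covers, for instance, all symmetric and exterior powers for $\GL_n$, and tensor products with any number of factors.

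The method of Tate also needs the theta function to be automorphic. To state this, put $\CF'_{\rho,\psi}(\phi)(g):=\CF_{\rho,\psi}(\phi)(\tp g)$. For the standard representation, this replaces the pairing $\mathrm{tr}(xy)$ by $\mathrm{tr}(x\,\tp y)$.

\begin{thm}[Theta Functions]\label{thm:theta}
Let $G$ be a product of general linear groups. There is a linear functional $\epsilon'_\rho$ on $\CS_\rho(G(\BA))$ that satisfies {\rm(P1)}, is invariant under $\CF'_{\rho,\psi}$, and is invariant under left translation by $G(k)$. Consequently, $\Theta(\phi,g):=\epsilon'_\rho(\phi(g\,\cdot))$ is a function on $G(\BA)/G(k)$, and
\[
\Theta(\phi,g)=\Theta(\CF'_{\rho,\psi}(\phi),\tp g^{-1})
\]
for all $\phi\in\CS_\rho(G(\BA))$ and $g\in G(\BA)$.
\end{thm}

Our last result concerns all split groups. We call certain Bernstein components of $G(k_v)$ {\sl regular} (Definition \ref{dfn:reg}). All principal series components are regular.

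\begin{thm}[General Reductive Groups]\label{thm:G}
Let $G$ be any split connected reductive group, and let $\rho$ satisfy \eqref{rho}.
\begin{enumerate}
\item There is a linear functional on $\CS_\rho(G(\BA))$, invariant under $G(k)\times G(k)$ and under $\CF_{\rho,\psi}$, that equals $\sum_{\gamma\in G(k)}\phi(\gamma)$ whenever two local components of $\phi=\otimes_v\phi_v$ have compact support.
\item There is a linear functional on $\CS_\rho(G(\BA))$, invariant under $\CF_{\rho,\psi}$, that equals $\sum_{\gamma\in G(k)}\phi(\gamma)$ whenever one local component has compact support and belongs to the sum of the regular Bernstein components.
\end{enumerate}
\end{thm}

These theorems fall short of the full proposal in several ways. They say nothing about number fields. They use the Langlands parametrization over function fields, so they give no new proof of the functional equation. We do not obtain (P1) and two-sided $G(k)$-invariance for a single functional on the whole space. Finally, our functionals involve a choice of linear extension, and we do not write the boundary terms as sums over rational points of the reductive monoid of $(G,\rho)$.

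\subsection{Main idea of the proofs}\label{ssec-idea}

The difference between the sums of $\phi$ and of $\CF_{\rho,\psi}(\phi)$ over $G(k)$ comes from the poles of zeta integrals. The problem is to divide it into a boundary term for $\phi$ and one for $\CF_{\rho,\psi}(\phi)$.

By Grothendieck's formula, each $L$-function is a quotient $P_1/(P_0P_2)$ of polynomials. Every place where $\phi$ has compact support contributes a factor $P_0$ to the zeta integral. Every place where $\CF_{\rho,\psi}(\phi)$ has compact support contributes a factor $P_2$. On the tempered spectrum, the zeros of $P_0$ and $P_2$ lie on opposite sides of the central line. On the residual spectrum they can coincide. For the trivial representation of $\GL_2$, the standard $L$-function $\zeta_k(s-\frac12)\zeta_k(s+\frac12)$ has one pole of each kind at $s=\frac12$. Compact support at one place removes only one of them. Hence sorting the poles by their position does not give (P1).

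We prescribe the functional on the two subspaces where it is forced, and prove that the prescriptions agree on the intersection, after passing to coinvariants. For one-sided coinvariants, agreement can be tested against cuspidal Eisenstein series at a generic parameter. For general linear groups, $P_0$ and $P_2$ are coprime there, and the residual spectrum never enters. For two-sided coinvariants we need the whole spectrum. We then use two places, and the fact that $P_0/P_2$ and $P_2/P_0$ have no common pole. This requires no Ramanujan bound.

\subsection{Structure of the paper}

Section \ref{sec-local} recalls the Langlands parametrization and sets up the local theory. Section \ref{sec-global} bounds the poles of global zeta integrals and proves a gluing lemma. Theorems \ref{thm:BK} and \ref{thm:theta} are proved in Section \ref{sec-GL}, and Theorem \ref{thm:G} in Section \ref{sec-G}.

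\section{Local Schwartz Spaces and Fourier Operators}\label{sec-local}

For a place $v$, let $d_v$ be its degree, $W_v$ the Weil group, $I_v$ the inertia group, and $\Fr_v$ a geometric Frobenius element. Put $K_v=G(\mathcal{O}_v)$ and $\CH_v=C_c^\infty(G(k_v))$. We give $K_v$ volume one.

For $g$ in $G(\BA)$ or $G(k_v)$, define $\deg g$ by $|\nu(g)|=q^{-\deg g}$. Elements of $G(k)$ have degree zero in $G(\BA)$. Write $\phi[d]$ for the part of a function $\phi$ supported in degree $d$. We use the variable $t=q^{\frac12-s}$ and the ring $R=\BC[t,t^{-1}]$, and put $\pi(t)=\pi\otimes t^{\deg}$.

Suppose that $\phi$ is bi-invariant under a compact open subgroup and that each $\phi[d]$ has compact support. For an admissible representation $\Pi$, the {\bf zeta integral} is the formal series
\begin{equation}\label{zeta}
\CZ(t,\phi,\Pi):=\sum_{d\in\mathbb{Z}}\Pi(\phi[d])\,t^d .
\end{equation}
This is the normalization by $|\nu|^{s-\frac12}$ used in \cite{JLZ}. A change of normalization by a power of $|\nu|$ does not affect sums over $G(k)$. For a rational function $f$, the notation $\CZ\in fR$ means that every matrix entry of $\CZ$ is an expansion of an element of $fR$.

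\subsection{Langlands parameters}

Fix a prime $\ell\nmid q$ and an isomorphism $\overline{\mathbb{Q}}_\ell\cong\BC$. Class field theory is normalized so that uniformizers correspond to geometric Frobenius elements. We use the following results.

\begin{thm}\label{thm:par}
Let $M$ be a split connected reductive group.
\begin{enumerate}
\item {\rm(\cite{GnL}, \cite[Theorem I.9.6]{FS}, \cite{LH})} Every irreducible smooth representation $\pi$ of $M(k_v)$ has a semisimple parameter $\sigma_\pi\colon W_v\to M^\vee(\BC)$. The assignment is compatible with class field theory for tori, twists by characters, central characters, contragredients and normalized parabolic induction.
\item {\rm(\cite{VL18}, \cite{GnL})} Every irreducible cuspidal automorphic representation $\tau$ of $M(\BA)$ has a semisimple $\ell$-adic parameter $\sigma_\tau$ on the Weil group of $k$. It is unramified wherever $\tau$ is. At every place $v$, its restriction to $W_v$ has semisimplification $\sigma_{\tau_v}$.
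\item {\rm(\cite{Lf02}, \cite{GnL})} Let $M$ be a product of general linear groups. Then $\sigma_\pi$ is the semisimplification of the usual Langlands parameter of $\pi$. The restriction of $\sigma_\tau$ to $W_v$ corresponds to $\tau_v$ under the local Langlands correspondence, monodromy included. If $\tau$ is unitary, then $\sigma_\tau$ is pure of weight zero.
\end{enumerate}
\end{thm}

The sources state the global assertions for central characters of finite order. The general case follows by an unramified twist.

For an $\ell$-adic representation $U$ of $W_v$, put
\begin{align*}
L_v(t,U)&=\det\bigl(1-(q^{-\frac12}t)^{d_v}\Fr_v\mid U^{I_v}\bigr)^{-1},\\
\gamma_v(t,U)&=\varepsilon_v(t,U)\,L_v(t^{-1},U^\vee)/L_v(t,U).
\end{align*}
Here $\varepsilon_v(t,U)=\varepsilon(s,U,\psi_v)$, which is a unit of $R$. The factor $\gamma_v(t,U)$ depends only on the semisimplification $U^{\mathrm{ss}}$, and $L_v(t,U)^{-1}$ divides $L_v(t,U^{\mathrm{ss}})^{-1}$ (\cite[\S 8]{De73}).

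\subsection{The Fourier operator}

We identify the Bernstein center of $G(k_v)$ with the regular functions on the Bernstein variety (\cite{Ber84}). An element $z$ is {\sl homogeneous of degree $j$} if $z(\pi(t))=t^jz(\pi)$ for all irreducible $\pi$. In that case $(zh)[d+j]=z(h[d])$ for $h\in\CH_v$, as one sees by applying every $\pi(t)$. Define
\begin{gather*}
a_v(\pi)=L_v(1,\rho\circ\sigma_\pi)^{-1},\qquad
b_v(\pi)=L_v(1,\rho^\vee\circ\sigma_\pi)^{-1},\\
e_v(\pi)=\varepsilon_v(1,\rho\circ\sigma_\pi).
\end{gather*}

\begin{lem}\label{lem:abe}
The functions $a_v$, $b_v$ and $e_v$ belong to the Bernstein center. The element $a_v-1$ is a finite sum of homogeneous elements of degree at least $d_v$. The element $b_v-1$ is a finite sum of homogeneous elements of degree at most $-d_v$. The element $e_v$ is invertible, and is homogeneous on each Bernstein component.
\end{lem}

\begin{proof}
By Theorem \ref{thm:par}(1), the three functions depend only on the cuspidal support. Fix a component, given by the unramified twists $\pi_0\otimes\chi$ of a supercuspidal representation of a Levi subgroup $M$. View $\chi$ as an element of the connected center of $M^\vee$.

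Twisting by $\chi$ leaves the action of $I_v$ on $\rho\circ\sigma_{\pi_0}$ unchanged, and multiplies $\Fr_v$ by $\rho(\chi)$. Hence the characteristic polynomial of $\Fr_v$ on the inertia invariants has coefficients that are regular in $\chi$. Each weight space of the connected center is twisted by an unramified character, so $e_v$ is a non-zero constant times a character of $\chi$. By \eqref{rho}, passing from $\pi$ to $\pi(t)$ multiplies $\Fr_v$ by $t^{d_v}$. This gives the degrees.
\end{proof}

For $h\in\CH_v$, the series
\[
a_v^{-1}h:=\sum_{j\ge0}(1-a_v)^jh,\qquad b_v^{-1}h:=\sum_{j\ge0}(1-b_v)^jh
\]
are finite in each degree. The support of the first has degree bounded below, and that of the second has degree bounded above. Put $\CD_v=a_v^{-1}\CH_v$. For $\phi=a_v^{-1}h\in\CD_v$, so that $h=a_v\phi$, define
\begin{equation}\label{FO}
\phi^\sharp:=b_v^{-1}e_vh,\qquad \CF_{\rho,\psi}(\phi)(g):=\phi^\sharp(g^{-1}).
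\end{equation}
We shorten $\CF_{\rho,\psi}$ to $\CF$. The {\bf basic function} is $\BL_v:=a_v^{-1}\mathbf{1}_{K_v}$. The character $\det\rho$ of $G^\vee$ is a central cocharacter of $G$, and we put $c=(\det\rho)(-1)\in G(k)$.

\begin{pro}\label{pro:FO}
The operators in \eqref{FO} have the following properties.
\begin{enumerate}
\item The map $\phi\mapsto\phi^\sharp$ commutes with left and right translations.
\item The operator $\CF$ preserves $\CD_v$, and $\CF^2$ is translation by $c$.
\item If $\psi_v$ is unramified, then $\CF(\BL_v)=\BL_v$.
\item Let $\Pi$ be admissible, and suppose that the Bernstein center acts on $\Pi$ by the same scalars as on an irreducible $\pi$. Then, as rational functions,
\[
\CZ(t,\phi^\sharp,\Pi)=\gamma_v(t,\rho\circ\sigma_\pi)\,\CZ(t,\phi,\Pi).
\]
\end{enumerate}
\end{pro}

\begin{proof}
Part (1) holds because the Bernstein center commutes with translations.

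Write $h^\vee(g)=h(g^{-1})$ and $z^\vee(\pi)=z(\pi^\vee)$, so that $(zh)^\vee=z^\vee h^\vee$. Compatibility with contragredients gives $b_v^\vee=a_v$. Thus $\CF(a_v^{-1}h)=a_v^{-1}e_v^\vee h^\vee$, and $\CF^2$ is the action of $e_ve_v^\vee$. The value of this element at $\pi$ is $\det(\rho\circ\sigma_\pi)(-1)$, which is the central character of $\pi$ at $c$. This proves (2).

If $\psi_v$ is unramified, then $e_v=1$ on the unramified component, which gives (3).

In (4), the two series are expansions of $\CZ(t,h,\Pi)$ multiplied by $e_v(\pi(t))b_v(\pi(t))^{-1}$ and by $a_v(\pi(t))^{-1}$, respectively. The ratio of these factors is $\gamma_v(t,\rho\circ\sigma_\pi)$.
\end{proof}

\subsection{The Schwartz space}

The space $\CD_v$ is too large, because $a_v$ ignores monodromy. We now cut it down.

Fix a split maximal torus of $G$. A {\sl cuspidal datum} consists of a parabolic subgroup $P=MN$, with $M$ containing this torus, and an irreducible cuspidal automorphic representation $\tau$ of $M(\BA)$, not necessarily unitary. We denote the datum by $\tau$, and the normalized induced representation by $\RI(\tau)=\otimes_v\RI_v(\tau)$. Put $V_\tau=\rho\circ\sigma_\tau$. This representation is semisimple, and is determined by $\tau$ by the Chebotarev density theorem. In particular $V_{\tau^\vee}\cong V_\tau^\vee$. By Theorem \ref{thm:par} and Proposition \ref{pro:FO}(4),
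\begin{equation}\label{LFE}
\CZ(t,\phi^\sharp,\RI_v(\tau))=\gamma_v(t,V_\tau)\,\CZ(t,\phi,\RI_v(\tau)),\qquad\phi\in\CD_v.
\end{equation}

\begin{dfn}[$\rho$-Schwartz Space]\label{dfn:S}
The space $\CS_v=\CS_\rho(G(k_v))$ consists of those $\phi\in\CD_v$ for which $\CZ(t,\phi,\RI_v(\tau))\in L_v(t,V_\tau)R$ for every cuspidal datum $\tau$.
\end{dfn}

The definition refers to the global field, in order to make the space as large as our arguments allow. Proposition \ref{pro:GL} compares it with the local theory.

\begin{pro}\label{pro:S}
The space $\CS_v$ contains $\CH_v$ and $\BL_v$. It is stable under left and right translations, under the Bernstein center, and under $\CF$.
\end{pro}

\begin{proof}
Only the assertions about $\BL_v$ and $\CF$ need comment. The zeta integral of $\BL_v$ vanishes unless $\tau_v$ is unramified. In that case $V_\tau$ is unramified at $v$, and the zeta integral is $L_v(t,V_\tau)$ times the projection to the $K_v$-fixed vectors.

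For $\phi\in\CS_v$, the series $\CZ(t,\CF(\phi),\RI_v(\tau^\vee))$ is the transpose of $\CZ(t^{-1},\phi^\sharp,\RI_v(\tau))$. By \eqref{LFE} it lies in
\[
\gamma_v(t^{-1},V_\tau)L_v(t^{-1},V_\tau)R=L_v(t,V_{\tau^\vee})R.\qedhere
\]
\end{proof}

\begin{pro}\label{pro:GL}
Let $G$ be a product of general linear groups.
\begin{enumerate}
\item The map $\phi(g)\mapsto\phi(\tp g)$ preserves $\CS_v$, fixes $\BL_v$, and commutes with $\CF$.
\item Let $\phi$ be bi-invariant under a compact open subgroup. Suppose that each $\phi[d]$ has compact support, and that $\phi[d]=0$ for $d\ll0$. Suppose also that $\CZ(t,\phi,\pi)\in L(s,\pi,\rho)R$ for every irreducible $\pi$, where $L(s,\pi,\rho)$ is the Langlands local $L$-factor. Then $\phi\in\CS_v$.
\end{enumerate}
\end{pro}

\begin{proof}
Let $\vartheta(g)=\tp g^{-1}$. The operator by which $h(\tp g)$ acts on $\Pi$ is the transpose of $(\Pi^\vee\circ\vartheta)(h)$. By the theorem of Gelfand and Kazhdan (\cite{BZ76}), $\pi^\vee\circ\vartheta\cong\pi$ for irreducible $\pi$. Hence transposition commutes with the Bernstein center. It preserves degrees, so it preserves $\CD_v$, fixes $\BL_v$ and commutes with $\CF$. The representation $\RI_v(\tau)^\vee\circ\vartheta$ is induced from $\tau_v$ along the opposite parabolic subgroup. Thus the condition in Definition \ref{dfn:S} is preserved, which proves (1).

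For (2), we use the following observation. Consider a Laurent series in $t$ whose coefficients are regular functions on a complex torus. If it specializes to a Laurent polynomial at every point of a non-empty Zariski open set, then it has only finitely many non-zero coefficients. Indeed, that open set is not covered by countably many proper closed subsets.

Put $h=a_v\phi$, defined degree by degree. Since $L(s,\pi,\rho)^{-1}$ divides $a_v(\pi(t))$, we have $\CZ(t,h,\pi)\in R$ for all irreducible $\pi$. Only finitely many Bernstein components contribute to $h$. On each of them, the representations induced from the unramified twists of a supercuspidal representation are generically irreducible. By the observation, $h[d]$ kills all these representations for $d\gg0$. Hence $h\in\CH_v$ and $\phi\in\CD_v$.

Now let $\tau$ be a cuspidal datum, and let $\chi$ run over the unramified characters of $M(k_v)$. For generic $\chi$, the representation $\Pi_\chi$ induced from $\tau_v\otimes\chi$ is irreducible and has the Langlands parameter of $\tau_v\otimes\chi$ (\cite{Z80}). Apply the observation to
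\[
L(s,\tau_v\otimes\chi,\rho)^{-1}\CZ(t,\phi,\Pi_\chi)
\]
and put $\chi=1$. Since $L(s,\tau_v,\rho)=L_v(t,V_\tau)$ by Theorem \ref{thm:par}(3), we obtain $\phi\in\CS_v$.
\end{proof}

By \cite[Theorems 1.2 and 1.4]{HY26}, the Schwartz functions of Hsu and Yao have compact support on the reductive monoid, and their zeta integrals lie in $L(s,\pi,\rho)R$. After multiplication by $|\nu|^{1/2}$, they therefore satisfy the hypotheses of (2). Their Fourier operator agrees with ours, because both satisfy the same functional equation for every irreducible $\pi$. For other groups, we do not claim that $\CS_v$ contains their conditionally defined space.

\section{Poles of Global Zeta Integrals}\label{sec-global}

Let $\CS=\CS_\rho(G(\BA))$ be the restricted tensor product of the spaces $\CS_v$ with respect to the functions $\BL_v$. Put $\CF=\otimes_v\CF$ and $\phi^\sharp(g)=\CF(\phi)(g^{-1})$. The function $\BL_v-\mathbf{1}_{K_v}$ is supported in degrees at least $d_v$, and there are finitely many places of each degree. Hence, for $\phi\in\CS$, every $\phi[d]$ has compact support, and $\phi[d]=0$ for $d\ll0$. In particular,
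\[
\Sigma(\phi):=\sum_{\gamma\in G(k)}\phi(\gamma)
\]
is a finite sum, and
\begin{equation}\label{defect}
\Sigma(\phi)-\Sigma(\CF(\phi))=\sum_{\gamma\in G(k)}\bigl(\phi[0]-\phi^\sharp[0]\bigr)(\gamma).
\end{equation}

For $r\ge1$, let $\CA_r\subset\CS$ be the span of the pure tensors with $\phi_v\in\CH_v$ at $r$ or more places. Put $\CB_r=\CF(\CA_r)$. By Proposition \ref{pro:FO}(2), $\CB_r$ is the span of the pure tensors with $\phi_v^\sharp\in\CH_v$ at $r$ or more places.

\subsection{Two kinds of poles}

Fix a cuspidal datum $\tau$, and write $V=V_\tau$. Let $V^{\mathrm{geo}}$ and $V_{\mathrm{geo}}$ be the invariants and coinvariants under the geometric Galois group. Grothendieck's formula reads
\begin{equation}\label{Groth}
L(t,V):=\prod_vL_v(t,V)=\frac{P_1(t)}{P_0(t)P_2(t)},
\end{equation}
where $P_1$ is a polynomial and
\begin{align*}
P_0(t)&=\det(1-q^{-\frac12}t\,\Fr\mid V^{\mathrm{geo}}),\\
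P_2(t)&=\det(1-q^{\frac12}t\,\Fr\mid V_{\mathrm{geo}}).
\end{align*}
Let $S$ be a finite set of places outside which $V$ and $\psi$ are unramified. Poincar\'e duality and the product formula (\cite{De73}, \cite{Lau87}) give
\begin{equation}\label{GFE}
L^S(t,V)=\prod_{v\in S}\gamma_v(t,V)\cdot L^S(t^{-1},V^\vee).
\end{equation}

\begin{lem}\label{lem:div}
For every place $v$, the polynomial $P_0(t)$ divides $L_v(t,V)^{-1}$ in $R$, and $P_2(t)$ divides $L_v(t^{-1},V^\vee)^{-1}$ in $R$.
\end{lem}

\begin{proof}
The space $V^{\mathrm{geo}}$ lies in $V^{I_v}$, and $\Fr_v$ acts on it as $\Fr^{d_v}$. Since $1-x$ divides $1-x^{d_v}$, the first assertion follows. The dual of $V_{\mathrm{geo}}$ is $(V^\vee)^{\mathrm{geo}}$. Hence $P_2(t)$ is a unit of $R$ times the polynomial $P_0$ of $V^\vee$ evaluated at $t^{-1}$. The second assertion now follows from the first.
\end{proof}

\begin{pro}\label{pro:poles}
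For $\phi\in\CS$, the series $\CZ(t,\phi,\RI(\tau))$ and $\CZ(t,\phi^\sharp,\RI(\tau))$ are the expansions at $t=0$ and at $t=\infty$ of a single rational function $\CZ$. It has the following properties.
\begin{enumerate}
\item If $\phi\in\CA_r$, then $\CZ\in P_0^{r-1}P_2^{-1}R$.
\item If $\phi\in\CB_r$, then $\CZ\in P_2^{r-1}P_0^{-1}R$.
\item If $\phi$ is a pure tensor with $\phi_v\in\CH_v$ and $\phi_w^\sharp\in\CH_w$ for two places $v\ne w$, then $\CZ\in R$.
\end{enumerate}
The same assertions hold for every subquotient of $\RI(\tau)$.
\end{pro}

\begin{proof}
We may take $\phi$ to be a pure tensor. Choose $S$ so that, outside $S$, the representation $\tau$ and the character $\psi$ are unramified and $\phi_v=\BL_v$. On the vectors fixed by $\prod_{v\notin S}K_v$, the two series are
\[
L^S(t,V)\bigotimes_{v\in S}\CZ(t,\phi_v,\RI_v(\tau))
\]
and
\[
L^S(t^{-1},V^\vee)\bigotimes_{v\in S}\CZ(t,\phi^\sharp_v,\RI_v(\tau)).
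\]
They represent the same rational function by \eqref{LFE} and \eqref{GFE}.

By Definition \ref{dfn:S}, we can write $\CZ=L(t,V)\bigotimes_{v\in S}Q_v$ with
\[
Q_v=L_v(t,V)^{-1}\CZ(t,\phi_v,\RI_v(\tau))\in R.
\]
If $\phi_v\in\CH_v$, then $Q_v\in L_v(t,V)^{-1}R$. If $\phi_v^\sharp\in\CH_v$, then \eqref{LFE} gives $Q_v\in L_v(t^{-1},V^\vee)^{-1}R$. By Lemma \ref{lem:div}, $Q_v$ is divisible by $P_0$ in the first case and by $P_2$ in the second. Together with \eqref{Groth}, this proves (1), (2) and (3).

Matrix coefficients of a subquotient are matrix coefficients of $\RI(\tau)$, which gives the last assertion.
\end{proof}

\subsection{Testing against cuspidal Eisenstein series}

For a cuspidal datum $\tau$ on $M$, let $X(M)$ be the complex torus of characters of $M(\BA)/M(\BA)^1$. Let $X(\tau)^+\subset X(M)$ be the open Godement region, where the Eisenstein series $E(g,u)$ converge absolutely for $u\in\RI(\tau\otimes\chi)$. If $M=G$, this region is all of $X(M)$ and $E(g,u)$ is a cusp form. Define
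\begin{equation}\label{Z-Eis}
Z(t,\phi,u):=\sum_dt^d\int_{G(\BA)}\phi[d](g)E(g,u)\ud g .
\end{equation}
The coefficient of $t^d$ is $E(1,\RI(\tau\otimes\chi)(\phi[d])u)$, so Proposition \ref{pro:poles} applies to this series.

\begin{lem}\label{lem:test}
Let $\phi\in\CS$. Suppose that, for every cuspidal datum $\tau$, there is a dense set of $\chi\in X(\tau)^+$ such that $Z(t,\phi,u)\in R$ for all $u\in\RI(\tau\otimes\chi)$. Then $\Sigma(\phi)=\Sigma(\CF(\phi))$.
\end{lem}

\begin{proof}
The function
\[
f(g)=\sum_{\gamma\in G(k)}\bigl(\phi[0]-\phi^\sharp[0]\bigr)(\gamma g)
\]
is smooth and compactly supported on $G(k)\backslash G(\BA)$. By unfolding, its integral against $E(\cdot,u)$ is the difference of the constant coefficients of $Z(t,\phi,u)$ and $Z(t,\phi^\sharp,u)$. For $\chi$ in the given dense set, these series are the two expansions of a Laurent polynomial, so the integral is zero. By continuity it is zero for all $\chi\in X(\tau)^+$.

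Pseudo-Eisenstein series attached to cuspidal data are integrals of these Eisenstein series, and they span a dense subspace of $L^2$ (\cite[II.1.11, II.1.12]{MW95}). Hence $f=0$. By \eqref{defect}, $f(1)=\Sigma(\phi)-\Sigma(\CF(\phi))$.
\end{proof}

\subsection{A gluing lemma}

\begin{lem}\label{lem:glue}
Let $\CA\subset\CS$ be a subspace stable under translation by $c$, and put $\CB=\CF(\CA)$. Let $\CN$ be a subspace of $\ker\Sigma$. Suppose that
\begin{equation}\label{compat}
\Sigma(\phi)=\Sigma(\CF(\phi))\quad\text{for all }\phi\in(\CA+\CN)\cap\CB .
\end{equation}
Let $T$ be a linear operator on $\CS$ with $T^2=\CF^2$, $T(\CA)=\CB$ and $\Sigma\circ T=\Sigma\circ\CF$. Then there is a $T$-invariant linear functional on $\CS$ that equals $\Sigma$ on $\CA$. If $T(\CN)\subset\CN$, it can be chosen to vanish on $\CN$.
\end{lem}

\begin{proof}
By \eqref{compat}, there is a linear functional on $\CA+\CN+\CB$ that equals $\Sigma$ on $\CA+\CN$ and $\Sigma\circ\CF$ on $\CB$. Extend it to a linear functional $\epsilon_0$ on $\CS$. Since $c^2=1$, we have $T^4=1$. Hence
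\[
\epsilon:=\frac14\sum_{i=0}^3\epsilon_0\circ T^i
\]
is $T$-invariant.

Let $\phi\in\CA$. Because $c\in G(k)$, we have $T^2\phi\in\CA$ and $\Sigma(T^2\phi)=\Sigma(\phi)$. Also $T\phi\in\CB$, so that
\[
\epsilon_0(T\phi)=\Sigma(\CF(T\phi))=\Sigma(T^2\phi)=\Sigma(\phi).
\]
Replacing $\phi$ by $T^2\phi$, we find that all four terms of the sum equal $\Sigma(\phi)$. The last assertion holds because $\epsilon_0$ vanishes on $\CN$.
\end{proof}

\section{Theorems \ref{thm:BK} and \ref{thm:theta}}\label{sec-GL}

In this section $G$ is a product of general linear groups.

\begin{lem}\label{lem:coprime}
Let $\tau$ be a cuspidal datum on $M$. For $\chi$ in a non-empty Zariski open subset of $X(M)$, the polynomials $P_0$ and $P_2$ attached to $\tau\otimes\chi$ are coprime.
\end{lem}

\begin{proof}
View $\chi$ as an element of the center of $M^\vee$. Twisting by $\chi$ leaves the geometric Galois action on $V_\tau$ unchanged, and multiplies $\Fr$ by $\rho(\chi)$. Thus $P_0$ and $P_2$ have constant degrees, and their resultant is a regular function of $\chi$.

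Choose $\chi$ so that $\tau\otimes\chi$ is unitary. By Theorem \ref{thm:par}(3), the zeros of $P_0$ then lie on $|t|=q^{\frac12}$, and those of $P_2$ on $|t|=q^{-\frac12}$. So the resultant is not identically zero.
\end{proof}

Let $\CN_1\subset\CS$ be the span of the functions $\xi(\gamma\,\cdot)-\xi$, for $\xi\in\CS$ and $\gamma\in G(k)$. Clearly $\Sigma$ vanishes on $\CN_1$.

\begin{pro}\label{pro:one}
If $\phi\in(\CA_1+\CN_1)\cap\CB_1$, then $\Sigma(\phi)=\Sigma(\CF(\phi))$.
\end{pro}

\begin{proof}
Write $\phi=\phi'+\eta$ with $\phi'\in\CA_1$ and $\eta\in\CN_1$. Let $\tau$ be a cuspidal datum, take $\chi\in X(\tau)^+$ in the open set of Lemma \ref{lem:coprime}, and let $u\in\RI(\tau\otimes\chi)$.

Translation by $G(k)$ preserves degrees, and $E(\cdot,u)$ is left $G(k)$-invariant. Hence \eqref{Z-Eis} gives $Z(t,\eta,u)=0$. Applying Proposition \ref{pro:poles}(2) to $\phi$ and Proposition \ref{pro:poles}(1) to $\phi'$, we obtain
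\[
Z(t,\phi,u)=Z(t,\phi',u)\in P_0^{-1}R\cap P_2^{-1}R=R .
\]
Such $\chi$ are dense in $X(\tau)^+$, so Lemma \ref{lem:test} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BK}]
Apply Lemma \ref{lem:glue} with $\CA=\CA_1$, $\CN=0$ and $T=\CF$. Condition \eqref{compat} follows from Proposition \ref{pro:one}. The resulting functional satisfies (P1) and (P2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:theta}]
Take $\CA=\CA_1$, $\CN=\CN_1$ and $T=\CF'_{\rho,\psi}$. Transposition preserves $\CA_1$ and $G(k)$, and it commutes with $\CF$ by Proposition \ref{pro:GL}(1). Hence $T$ satisfies the hypotheses of Lemma \ref{lem:glue}.

From $(T\phi)(x)=\phi^\sharp(\tp x^{-1})$ and Proposition \ref{pro:FO}(1), we get
\begin{equation}\label{equiv}
T(\phi(g\,\cdot))=(T\phi)(\tp g^{-1}\,\cdot),\qquad g\in G(\BA).
\end{equation}
In particular $T(\CN_1)\subset\CN_1$. Lemma \ref{lem:glue} and Proposition \ref{pro:one} now give a $T$-invariant functional $\epsilon'_\rho$ that satisfies (P1) and vanishes on $\CN_1$.

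Vanishing on $\CN_1$ is invariance under left translation by $G(k)$, and gives $\Theta(\phi,g\gamma)=\Theta(\phi,g)$. The functional equation of $\Theta$ follows from \eqref{equiv}.
\end{proof}

\begin{rmk}
Properties {\rm(P1)} and {\rm(P2)} determine $\epsilon_\rho$ on $\CA_1+\CB_1$, where it is therefore invariant under $G(k)\times G(k)$. The only choice in the construction is the extension beyond this subspace.
\end{rmk}

\section{Theorem \ref{thm:G}}\label{sec-G}

Let $G$ be any split connected reductive group. Cuspidal representations of its Levi subgroups need not be tempered, so Lemma \ref{lem:coprime} is no longer available.

\subsection{Two-sided invariance}

We recall the spectral expansion of the automorphic kernel (\cite[VI.2.1]{MW95}; see also \cite{LL25}). There is a measure $\mathrm{d}\omega$ on a set of pairs $\omega=(P,\pi)$, where $\pi$ is an irreducible unitary representation in the discrete spectrum of a Levi subgroup of $P$, such that
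\begin{equation}\label{spec}
\sum_{\gamma\in G(k)}h(\gamma)=\int\lambda_\omega(h)\ud\omega,\qquad h\in C_c^\infty(G(\BA)).
\end{equation}
Here
\[
\lambda_\omega(h)=\sum_uE(1,\Pi_\omega(h)u)\,\overline{E(1,u)},
\]
the representation $\Pi_\omega$ is induced from $\pi$, and $u$ runs over an orthonormal basis of its vectors fixed by a sufficiently small compact open subgroup.

Each $\lambda_\omega$ is invariant under $G(k)\times G(k)$, because Eisenstein series are automorphic. Each $\Pi_\omega$ is a subquotient of $\RI(\tau)$ for some cuspidal datum $\tau$ (\cite{L79}).

Let $\CN_2\subset\CS$ be the span of the functions $\xi(\gamma\cdot\gamma')-\xi$, for $\xi\in\CS$ and $\gamma,\gamma'\in G(k)$.

\begin{pro}\label{pro:two}
If $\phi\in(\CA_2+\CN_2)\cap\CB_2$, then $\Sigma(\phi)=\Sigma(\CF(\phi))$.
\end{pro}

\begin{proof}
Fix $\omega$. Let $P_0$ and $P_2$ be attached to a datum $\tau$ such that $\Pi_\omega$ is a subquotient of $\RI(\tau)$. The series
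\[
Z_\omega(t,\xi)=\sum_d\lambda_\omega(\xi[d])t^d
\]
is a linear combination of matrix entries of $\CZ(t,\xi,\Pi_\omega)$, and it vanishes for $\xi\in\CN_2$. Proposition \ref{pro:poles} with $r=2$ therefore gives
\[
Z_\omega(t,\phi)\in\frac{P_0}{P_2}R\ \cap\ \frac{P_2}{P_0}R .
\]
At each point of $\BC^\times$, at least one of $P_0/P_2$ and $P_2/P_0$ is regular. Hence $Z_\omega(t,\phi)\in R$.

The expansions of this function at $0$ and $\infty$ thus coincide, so $\lambda_\omega(\phi[0]-\phi^\sharp[0])=0$. This holds for every $\omega$, and we conclude by \eqref{spec} and \eqref{defect}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:G}(1)]
The space $\CN_2$ lies in $\ker\Sigma$, and is stable under $\CF$ by Proposition \ref{pro:FO}(1). By Proposition \ref{pro:two}, we may apply Lemma \ref{lem:glue} with $\CA=\CA_2$, $\CN=\CN_2$ and $T=\CF$.
\end{proof}

\subsection{Compact support at one place}

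\begin{dfn}\label{dfn:reg}
A Bernstein component of $G(k_v)$ is {\bf regular} if it contains an irreducible $\pi$ for which $a_v(\pi(t))$ and $b_v(\pi(t))$ are coprime in $R$. We write $\CH_v^{\mathrm{reg}}\subset\CH_v$ for the sum of the regular components.
\end{dfn}

If $\sigma_\pi$ has bounded image, the zeros of the two polynomials lie on $|t|=q^{\frac12}$ and $|t|=q^{-\frac12}$ respectively, so the component of $\pi$ is regular. In particular, all principal series components are regular. Since $b_v^\vee=a_v$, regularity is preserved by passing to contragredients.

\begin{lem}\label{lem:same}
Let $\phi\in\CS$ be a pure tensor. Suppose that $\phi_v\in\CH_v^{\mathrm{reg}}$ and $\phi_v^\sharp\in\CH_v$ at the same place $v$. Then $\CZ(t,\phi,\RI(\tau))\in R$ for every cuspidal datum $\tau$.
\end{lem}

\begin{proof}
By \eqref{FO}, we have $b_v\phi_v^\sharp=e_va_v\phi_v$ in $\CH_v$. Consider a regular component, and let $J_\chi$ be its family of representations induced from the unramified twists of a supercuspidal representation. Write $a_v(\chi,t)$ and $b_v(\chi,t)$ for the scalars by which $a_v$ and $b_v$ act on $J_\chi(t)$.

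The extreme coefficients of these Laurent polynomials are invertible functions of $\chi$. By regularity, their resultant is not identically zero. Hence, for generic $\chi$, the identity above shows that $b_v(\chi,t)$ divides $\CZ(t,\phi_v,J_\chi)$. The remainder on division by $b_v(\chi,t)$ depends regularly on $\chi$, so the divisibility holds for all $\chi$.

If $\RI_v(\tau)$ lies in a non-regular component, the zeta integral is zero. Otherwise $\RI_v(\tau)$ is a subquotient of some $J_\chi$, and $b_v(\chi,t)$ is divisible by $L_v(t^{-1},V_\tau^\vee)^{-1}$. The factor $Q_v$ in the proof of Proposition \ref{pro:poles} is then divisible by
\[
L_v(t,V_\tau)^{-1}L_v(t^{-1},V_\tau^\vee)^{-1}.
\]
By Lemma \ref{lem:div} it is divisible by $P_0P_2$, and the assertion follows from \eqref{Groth}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:G}(2)]
Let $\CA$ be the span of the pure tensors with $\phi_v\in\CH_v^{\mathrm{reg}}$ at some place, and put $\CB=\CF(\CA)$. We claim that $\CA\cap\CB$ is spanned by pure tensors with $\phi_v\in\CH_v^{\mathrm{reg}}$ and $\phi_w\in\CF(\CH_w^{\mathrm{reg}})$, for two places $v$ and $w$ that may coincide.

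For each $v$, choose a basis of $\CS_v$ that contains a basis of $\CH_v^{\mathrm{reg}}$ and a basis of $\CF(\CH_v^{\mathrm{reg}})$. Such a basis exists for any two subspaces of a vector space. Given an element of $\CA\cap\CB$, choose a finite set $S$ that contains every place involved in its two expressions. The element then lies in two subspaces of $\bigotimes_{v\in S}\CS_v$, defined like $\CA$ and $\CB$. Each of them is spanned by a subset of the tensor product basis. Their intersection is spanned by the common basis vectors, which proves the claim.

For each of these pure tensors, all the zeta integrals $\CZ(t,\phi,\RI(\tau))$ lie in $R$. This is Proposition \ref{pro:poles}(3) if $v\ne w$, and Lemma \ref{lem:same} if $v=w$. By Lemma \ref{lem:test}, condition \eqref{compat} holds with $\CN=0$. Lemma \ref{lem:glue} with $T=\CF$ completes the proof.
\end{proof}

\begin{rmk}
The same argument can be applied to $\CA_1$, with bases that respect the Bernstein decomposition. It reduces Conjecture \ref{cnj:BK} for $\CS$ to one case: the identity $\Sigma(\phi)=\Sigma(\CF(\phi))$ when $\phi_v$ lies in a non-regular component and both $\phi_v$ and $\CF(\phi_v)$ have compact support. We have not proved this case.
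\end{rmk}

\end{document}
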